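# Zamolodchikov dynamics of affine type and abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $T$- and $Y$-systems of a pair of finite Dynkin diagrams are periodic. We show that for a pair of affine Dynkin diagrams the autonomous $Y$-system is a translation on abelian varieties, and the $T$-system is solved by theta functions. This follows from a general theorem: the quiver of every noncommutative crepant resolution of a Gorenstein threefold singularity carries an integrable system whose fibres, on every symplectic leaf, are open subsets of abelian varieties. The toric case is due to Goncharov and Kenyon. Our proof uses no spectral curve. We derive a Liouville theorem for the fibres from wall-crossing in a Hall algebra, and then apply Kawamata's characterization of abelian varieties.

## 1. Introduction

### 1.1. $T$-systems and $Y$-systems of affine type

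Let $Q$ be a bipartite recurrent quiver with vertex set $I$. As in [GP1], we encode it by a bigraph $(\Gamma,\Delta)$. The arrows from white to black vertices form $\Gamma$, the other arrows form $\Delta$, and the adjacency matrices $A_\Gamma,A_\Delta$ commute. Put $\epsilon_v=0$ for white $v$ and $\epsilon_v=1$ for black $v$. The *$T$-system* and the *$Y$-system* are
$$T_v(n+1)T_v(n-1)=\prod_{(u,v)\in\Gamma}T_u(n)+\prod_{(w,v)\in\Delta}T_w(n),$$
$$Y_v(n+1)Y_v(n-1)=\prod_{(u,v)\in\Gamma}\bigl(1+Y_u(n)\bigr)\prod_{(w,v)\in\Delta}\bigl(1+Y_w(n)^{-1}\bigr)^{-1}.$$
We use $T_v(n)$ for $n\equiv\epsilon_v$ and $Y_v(n)$ for $n\not\equiv\epsilon_v\pmod 2$. Setting $Y_v(n)=\prod_\Gamma T_u(n)/\prod_\Delta T_w(n)$ turns a solution of the first system into a solution of the second.

The initial values are $x_v=T_v(\epsilon_v)$, together with $y_v=Y_v(1)$ for white $v$ and $y_v=Y_v(0)^{-1}$ for black $v$. The shift $n\mapsto n+2$ is a birational map $\varphi$ in the variables $y$. It is a composition of mutations.

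Galashin and Pylyavskyy [GP1], extending Keller's theorem [Ke], proved that these systems are periodic exactly when all components of $\Gamma$ and $\Delta$ are finite $ADE$ diagrams. In [GP2] they related the case of one affine factor to linear recurrences. In [GP3] they classified the bigraphs with all components affine, and conjectured that their $Y$-systems are Arnold–Liouville integrable [GP3, Conjecture 9.1].

Conserved quantities alone do not solve a system, since their level sets can be arbitrary varieties. Our aim is to identify the level sets, and thereby to find what replaces periodicity.

### 1.2. The toric case and its history

When both diagrams have type $\hat A$, the quiver comes from a bipartite graph on a torus. For such graphs Goncharov and Kenyon [GK] constructed integrable systems from dimer partition functions. The level sets are open subsets of Jacobians of spectral curves, and Fock [Fo] gave the solutions in theta functions. The solution of the Somos-4 recurrence by elliptic functions [Ho] is the best known instance.

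Dimer quivers are the quivers of noncommutative crepant resolutions of *toric* threefold singularities [Bro]. Five-dimensional gauge theory suggests that every Calabi–Yau threefold singularity has a family of abelian varieties, whose dimension is the number of compact exceptional divisors; see [Ne] and [GK, §1.6]. Some non-toric examples have been obtained from dimer systems by reduction [BGMS, KLLS], which again relies on a spectral curve. For a quiver such as $\hat E_8\otimes\hat E_8$ we know of no earlier candidate for such a curve.

Williams [Wi] identified the open Toda Hamiltonians with cluster characters of nonrigid modules, and suggested extending this to the systems of [GK]. Our Hamiltonians follow that suggestion, with modules of infinite dimension. See [MR] for a related count in the toric case.

### 1.3. Preliminaries

#### 1.3.1. Noncommutative crepant resolutions

Take a normal Gorenstein domain of dimension three, finitely generated over $\mathbb C$. A *noncommutative crepant resolution* [VdB] is an algebra $\operatorname{End}(M)$, with $M$ reflexive, which is Cohen–Macaulay and has finite global dimension.

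Write $M=\bigoplus_{i\in I}M_i$. Fix a closed point at which the completions of the $M_i$ are indecomposable and pairwise non-isomorphic. Let $R$ and $\Lambda$ be the completions of the domain and of $\operatorname{End}(M)$. Let $S_i$ be the simple $\Lambda$-modules, and put $\delta=(\operatorname{rk}M_i)\in\mathbb Z^I$. This vector is primitive, because $\operatorname{Hom}(M,R)$ has a finite projective resolution.

If the supports of two finitely generated $\Lambda$-modules meet only at the closed point, then
$$\operatorname{Ext}^i(L,N)\cong\operatorname{Ext}^{3-i}(N,L)^*.\tag{1.1}$$
This follows from the bimodule isomorphism $\Lambda\cong R\mathrm{Hom}_R(\Lambda,R)$ and local duality; see [IR]. So the Euler form $\langle L,N\rangle=\sum(-1)^i\dim\operatorname{Ext}^i(L,N)$ is skew-symmetric.

The matrix $B=(\langle S_i,S_j\rangle)$ is the exchange matrix of the quiver of $\Lambda$. We use $\langle\ ,\ \rangle$ also for the corresponding form on $\mathbb Q^I$. We will see that $B\delta=0$.

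#### 1.3.2. The Poisson torus

Put
$$\mathbb T=\{y\in(\mathbb C^*)^I: y^\delta=1\},\qquad \{y^a,y^b\}=\langle a,b\rangle\,y^{a+b}.$$
The *symplectic leaves* of $\mathbb T$ are the common level sets of the monomials $y^a$ with $a\in\mathbb Z^I\cap\ker B$. Their dimension is $\operatorname{rk}B$.

#### 1.3.3. McKay bigraphs

Let $U,U'$ be two-dimensional vector spaces. Let $G\subset SL(U)\times SL(U')$ be a finite group containing $(-1,-1)$. Its *McKay bigraph* (compare [Xi]) has as vertices the irreducible representations $\rho_v$, coloured by the action of $(-1,-1)$. The matrices $A_\Gamma$ and $A_\Delta$ describe tensoring with $U$ and with $U'$. We assume that $\Gamma$ and $\Delta$ share no edge, and we put $\delta_v=\dim\rho_v$.

**Example 1.1.** Let $G_1,G_2\subset SL_2$ be finite subgroups containing $-1$. The group $G_1\times G_2$ gives the tensor product of their affine Dynkin diagrams, and every tensor product of bipartite affine $ADE$ diagrams arises in this way. The group $\{(h,\pm h):h\in G_1\}$ gives the twist of an affine diagram.

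### 1.4. The main theorems and the outline of the proof

**Theorem 1.2.** *Let $\Lambda$ be as in §1.3.1, and let $g$ be the number of divisors over the closed point in a crepant resolution. Then $\operatorname{rk}B=2g$. There are Laurent polynomials $H_1,\dots,H_g$ on $\mathbb T$ with the following properties on every symplectic leaf $\mathbb S$.*

1. *They Poisson commute and are algebraically independent.*
2. *Each component of a general fibre of $(H_1,\dots,H_g):\mathbb S\to\mathbb C^g$ is a Zariski open subset of an abelian variety of dimension $g$.*
3. *Their Hamiltonian vector fields extend to a basis of the translation invariant vector fields on this abelian variety.*

The theorem applies, for example, to the McKay quiver of every finite subgroup of $SL_3(\mathbb C)$, and to the cones over del Pezzo surfaces [VdB]. The main work is in parts (2) and (3).

**Theorem 1.3.** *The quiver of a McKay bigraph is the quiver of an algebra $\Lambda$ as above, and the $H_j$ can be chosen invariant under $\varphi$. A power of $\varphi$ preserves every symplectic leaf of $\mathbb T$ and acts on each of the abelian varieties of Theorem 1.2 by a translation.*

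Here $2g$ is the number of conjugacy classes of $G$ with different traces on $U$ and $U'$. For $\hat E_8\otimes\hat E_8$ the abelian varieties have dimension $36$.

**Theorem 1.4.** *Consider the $T$-system of a McKay bigraph with very general initial values in $\mathbb C^I$. There are an even integer $\Omega>0$, an abelian variety $\mathbb C^{g'}/\Pi$ with $g'\le g$, and a vector $u\in\mathbb C^{g'}$ such that for all $v$ and $n\equiv\epsilon_v$,*
$$T_v(n+\Omega k)=a\,b^k\,c^{k^2}\,\vartheta(ku)\qquad(k\in\mathbb Z).$$
*The constants $a,b,c$ and the theta function $\vartheta$ depend on $v$ and $n$, but not on $k$. In particular, $\tau_k=T_v(n+\Omega k)$ satisfies a nontrivial bilinear recurrence $\sum_{j=0}^d\alpha_j\tau_{k+j}\tau_{k-j}=0$ with coefficients independent of $k$.*

**Remark 1.5.** Theorem 1.3 proves a strong form of [GP3, Conjecture 9.1] for McKay bigraphs. Not every bigraph in the classification of [GP3] is a McKay bigraph, and we make no claim about the others.

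The restriction to $y^\delta=1$ is the usual autonomy condition [GK, BGM]. In general $\varphi$ multiplies the Casimir function $\prod_{v\text{ white}}y_v^{\delta_v}$ by a nonzero power of $y^\delta$, so a generic leaf off $\mathbb T$ has an infinite orbit. Solutions of the $T$-system satisfy the restriction automatically.

The paper is organized as follows. Section 2 defines the Hamiltonians, and Section 3 finds their leading terms. Section 4 contains the central step: a change of variables that keeps the Hamiltonians regular where their leading terms jump. In Section 5 we deduce that a function on a fibre is constant if it has no poles along the flows. Section 6 completes the proof of Theorem 1.2. Sections 7 and 8 prove Theorems 1.3 and 1.4.

## 2. Lattices give commuting Hamiltonians

We write $\hom$ and $\operatorname{ext}^i$ for dimensions, and $\chi$ for the topological Euler characteristic.

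An *arc* is a prime $\mathfrak p\subset R$ with $\dim R/\mathfrak p=1$ at which $R$ is regular and $M$ is free. Let $\mathbb C[[t]]$ be the normalization of $R/\mathfrak p$, and put $V=M\otimes_R\mathbb C((t))$. A *lattice* is a nonzero finitely generated $\Lambda$-submodule of $V$. It need not be stable under $t$.

Fix a $t$-stable lattice $L_0$. The image of $\Lambda$ spans $\operatorname{End}_{\mathbb C((t))}V$, and $R/\mathfrak p$ has finite codimension in $\mathbb C[[t]]$. Hence this image contains $t^\nu\operatorname{End}_{\mathbb C[[t]]}L_0$ for some $\nu$. So for every lattice $L$,
$$L\subset t^jL_0,\quad L\not\subset t^{j+1}L_0\quad\Longrightarrow\quad L\supset t^{j+\nu}L_0.\tag{2.1}$$

Thus the lattices with a given dimension vector relative to $L_0$ form a projective variety. Multiplication by $t$ subtracts $\delta$ from this vector, and up to this shift only finitely many of these varieties are nonempty. Since $tL_0\cong L_0$, we get $B\delta=0$.

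A *volume* on $V$ assigns to each lattice a vector $\operatorname{vol}L\in\mathbb Q^I$, so that
$$\operatorname{vol}L-\operatorname{vol}L'=\underline{\dim}\,L/L'\quad(L'\subset L),\qquad \langle a,L\rangle=\langle a,\operatorname{vol}L\rangle\quad(a\in\mathbb Z^I).\tag{2.2}$$
Two volumes differ by a vector in $\ker B$. Given a volume, define
$$\mathsf H_V=\sum_{m\bmod\mathbb Z\delta}\chi\{L:\operatorname{vol}L=m\}\;y^m .$$
This is a Laurent polynomial on $\mathbb T$ times a monomial with rational exponents. It is a periodic version of a cluster character [CC, DWZ].

**Example 2.1.** For $\mathbb C^3/\mathbb Z_3$ and the image of a line through the origin, the lattices form a chain, and $\mathsf H_V=y^c(1+y_1+y_1y_0)$. Substituting $y_j=(x_{j+1}/x_{j-1})^3$ gives $(x_0^3+x_1^3+x_2^3)/(x_0x_1x_2)$. The level sets are the cubics of the Hesse pencil.

**Proposition 2.2.** *Let $V,V'$ come from distinct arcs and be equipped with volumes. If $\langle L,L'\rangle=\langle\operatorname{vol}L,\operatorname{vol}L'\rangle$ for one pair of lattices, then $\{\mathsf H_V,\mathsf H_{V'}\}=0$.*

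*Proof.* By (2.2) the hypothesis holds for all pairs. Choose $r\in\mathfrak p\setminus\mathfrak p'$ and $r'\in\mathfrak p'\setminus\mathfrak p$. The element $r$ kills $L$ and is invertible on $V'$, so $\operatorname{Ext}^*(L,V')=0$. The same holds with the arcs interchanged, and (1.1) gives
$$\langle L,L'\rangle=\hom(L',V/L)-\hom(L,V'/L').\tag{2.3}$$

Fix $f\in\mathbb Q^I$. The pairs with $\operatorname{vol}L+\operatorname{vol}L'=f$ form a disjoint union of projective varieties. The map $(L,L')\mapsto(tL,t^{-1}L')$ permutes these varieties, with finitely many orbits. Let $P$ be the union of a set of representatives. The coefficient of $y^f$ in the bracket is $I_f=\int_P\langle L,L'\rangle\,d\chi$.

Let $P_n$ be the variety of pairs of total volume $f$ with $t^nL_0\subset L\subset t^{-n}L_0$ and $t^nL_0'\subset L'\subset t^{-n}L_0'$. Consider the variety of submodules of $t^{-n}L_0/t^nL_0\oplus t^{-n}L'_0/t^nL'_0$ with the corresponding dimension vector. Intersecting with one summand and projecting to the other gives two constructible maps from it to $P_n$. Over a stratification of $P_n$ they are vector bundles, of ranks
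$$h=\hom(L'/t^nL_0',\,t^{-n}L_0/L),\qquad h'=\hom(L/t^nL_0,\,t^{-n}L_0'/L').$$
Compute the virtual Poincaré polynomial of this variety in both ways, and differentiate at $1$. The result is $\int_{P_n}(h-h')\,d\chi=0$.

Every map $L'\to V/L$ kills $rL'$ and has image in $r'^{-1}L/L$, and symmetrically. Hence there is a constant $C$ such that the contribution of the $j$-th translate of $P$ has the following properties. It depends only on $\min(n+j,C)$ and $\min(n-j,C)$. It vanishes if either is less than $-C$. By (2.3), it equals $I_f$ if both equal $C$. So $0=2nI_f+O(1)$, and $I_f=0$. $\square$

## 3. Crepant resolutions and leading terms

### 3.1. Moduli spaces

Let $\theta$ be a real linear functional on $\mathbb Z^I$ with $\theta(\delta)=0$. We write $\ker\theta$ for its kernel in $\mathbb Q^I$. A finite-dimensional module $N$ is *semistable* if $\theta(N)=0$ and $\theta(N')\ge0$ for all submodules $N'$. It is *stable* if the inequality is strict for $0\ne N'\ne N$.

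The hyperplanes $\theta(d)=0$ with $0<d<\delta$ cut the space of such $\theta$ into finitely many *faces*. The open faces are *chambers*.

**Theorem 3.1** ([VdB, Theorem 6.3.1], after [BKR]). *For each chamber, the main component $X$ of the moduli space of stable modules of dimension $\delta$ is a crepant resolution of $\operatorname{Spec}R$. Its universal bundle $\mathcal E$ defines an equivalence $\Phi=R\Gamma(\mathcal E\otimes-):D^b(X)\to D^b(\Lambda)$.*

The dimension hypothesis of the cited theorem is automatic for threefolds. Let $E\subset X$ be the closed fibre, and let $D_1,\dots,D_g$ be its two-dimensional components. All crepant resolutions are isomorphic in codimension one, so the $D_j$ are identified across chambers.

The functor $\Phi$ identifies $\mathbb Z^I$ with the Grothendieck group of sheaves supported on $E$. Let $\operatorname{mult}_j(a)$ be the multiplicity of a class $a$ along $D_j$. The common kernel $F\subset\mathbb Q^I$ of these functionals has codimension $g$, and it is spanned by sheaves of dimension at most one. It depends on the chamber. For such a sheaf $\mathcal C$, Riemann–Roch gives
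$$\langle a,\mathcal C\rangle=-\sum_j\operatorname{mult}_j(a)\,D_j\cdot[\mathcal C].\tag{3.1}$$

The negativity lemma [KM, Lemma 3.39] says that a nonzero exceptional divisor cannot have degree zero on all contracted curves. Together with (3.1) it gives $F^\perp=F$. Hence $\ker B\subset F$ and $\operatorname{rk}B=2g$.

For each $j$, choose a smooth arc $\gamma_j:\operatorname{Spec}\mathbb C[[t]]\to X$ transversal to $D_j$ at a general point $p_j$. "General" means outside finitely many proper closed subsets, specified below. In particular, $\gamma_j$ has the same form in every chamber.

Let $V_j$ be the corresponding module. In a given chamber, $L_j=\gamma_j^*\mathcal E=\Phi(\gamma_{j*}\mathcal O)$ is a $t$-stable lattice in $V_j$, with $L_j/tL_j=\mathcal E_{p_j}$. By transversality, $\langle L_j,a\rangle=\operatorname{mult}_j(a)$.

This functional vanishes on $\ker B$, so $V_j$ has a volume. Fix one, and put $c_j=\operatorname{vol}L_j$. Then
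$$\langle c_j,a\rangle=\operatorname{mult}_j(a),\qquad F=\ker B\oplus\mathbb Qc_1\oplus\dots\oplus\mathbb Qc_g.\tag{3.2}$$
The arcs are disjoint in $X$, so $\langle L_i,L_j\rangle=0=\langle c_i,c_j\rangle$ for $i\neq j$. By Proposition 2.2, the functions $\mathsf H_j=\mathsf H_{V_j}$ commute. We let $H_j$ be a positive power of $\mathsf H_j$ with integer exponents.

### 3.2. Boundary stability conditions

Let $\theta$ lie in the closure of the chamber of $X$, so that every $\mathcal E_p$ is semistable. Write $\Phi^i$ for the cohomology modules of $\Phi$.

**Lemma 3.2.** *For every sheaf $\mathcal H$ supported on $E$, we have $\theta(\Phi^0\mathcal H)\ge0\ge\theta(\Phi^2\mathcal H)$.*

*Proof.* Let $N$ be a finite-dimensional module. The minimal free resolution of $\Phi^{-1}N$ at $p$ has rank $\operatorname{ext}^i(N,\mathcal E_p)$ in degree $-i$, and its cohomology is torsion. Using (1.1), we get two facts:

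- if $\operatorname{Hom}(N,\mathcal E_p)=0$ for all $p$, then $\Phi^{-1}N\in D^{\le-1}$;
- if $\operatorname{Hom}(\mathcal E_p,N)=0$ for all $p$, then $\Phi^{-1}N\in D^{\ge-1}$.

Suppose $\theta(\Phi^0\mathcal H)<0$. Then $\Phi^0\mathcal H$ has a nonzero submodule $N$ all of whose nonzero quotients have $\theta<0$. The first fact gives $\operatorname{Hom}(N,\Phi^0\mathcal H)=\operatorname{Hom}(\Phi^{-1}N,\mathcal H)=0$, a contradiction.

Suppose $\theta(\Phi^2\mathcal H)>0$. Then $\Phi^2\mathcal H$ has a nonzero quotient $N$ all of whose nonzero submodules have $\theta>0$. The second fact gives $\operatorname{Hom}(\Phi^2\mathcal H,N)=\operatorname{Hom}(\mathcal H[2],\Phi^{-1}N)=0$, again a contradiction. $\square$

For a curve $C\subset E$, the number $\theta(\mathcal O_C)\geq 0$ is the degree of $\sum\theta_i\,c_1(\mathcal E_i)$ on $C$. Call $C$ *null* if it is zero.

By [Ki] there is a birational contraction of $X$ whose contracted curves are the null curves. It comes from the map to the moduli space of semistable modules, which records Jordan–Hölder factors. (For real $\theta$, use rational points of the same face in the smallest rational subspace containing $\theta$.)

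**Lemma 3.3.**

1. *If $\theta(F)=0$, then $\theta=0$.*
2. *If $F\cap\ker\theta=\ker B$, then no $D_j$ is covered by null curves.*
3. *If $\ker\theta=\ker B$, then $\mathcal E_p$ is stable for general $p\in D_j$.*

*Proof.* (1) Twist $\mathcal O_{D_j}$ by a large positive or negative power of an ample line bundle. The result has only $\Phi^0$, or only $\Phi^2$. Its class is unchanged modulo $F$, so Lemma 3.2 gives $\theta(\mathcal O_{D_j})=0$.

(2) Null curves have classes in $\ker B$, so they have degree zero on $D_j$ by (3.1). By the negativity lemma, $D_j$ is not exceptional for the contraction above.

(3) Let $0\ne N\subsetneq\mathcal E_p$ have $\theta(N)=0$. No $\mathcal E_{p'}$ maps nontrivially to $N$, since $\mathcal E_{p'}$ and $\mathcal E_p$ are stable in the chamber. So $\Phi^{-1}N$ has only the cohomology sheaves $\mathcal H^{-1}$ and $\mathcal H^0$.

The long exact sequence gives $\Phi^0\mathcal H^{-1}=\Phi^1\mathcal H^0=\Phi^2\mathcal H^0=0$ and $\Phi^1\mathcal H^{-1}\subset N$. By Lemma 3.2 and semistability, $\theta(\mathcal H^{-1})\le0\le\theta(\mathcal H^0)$. The two values are equal, so both vanish. Thus both sheaves have classes in $\ker B\subset F$, and they are supported on null curves and points.

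The point $p$ lies in the support of $\Phi^{-1}N$. It is not isolated there, since otherwise $\mathcal E_p$ would map nontrivially to $N$. So $p$ lies on a null curve, and (2) applies. $\square$

We require the points $p_j$ to be as in (3), for each of the finitely many faces and chambers.

### 3.3. Leading terms

Fix a leaf $\mathbb S$. After choosing a base point, its coordinate ring is $\mathbb C[\mathfrak M]$, where $\mathfrak M=\mathbb Z^I/(\mathbb Z^I\cap\ker B)$. Put $\mathfrak N=\operatorname{Hom}(\mathfrak M,\mathbb R)$.

Call $\theta\in\mathfrak N$ *generic* if it is injective on $\mathfrak M$. The *initial form* $\operatorname{in}_\theta f$ of a Laurent polynomial is the sum of its terms with smallest $\theta$. Let $h_j(\theta)$ be this smallest value for $\mathsf H_j$.

**Proposition 3.4.** *Let $\theta$ be generic, and choose a chamber containing it in its closure. Every lattice $L\subset V_j$ satisfies $\theta(\operatorname{vol}L)\ge\theta(c_j)$, with equality only for $L=t^kL_j$.*

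*Consequently, $\operatorname{in}_\theta\mathsf H_j$ is a nonzero multiple of $y^{c_j}$, and the $H_j$ are algebraically independent on $\mathbb S$. The map $h=(h_1,\dots,h_g):\mathfrak N\to\mathbb R^g$ vanishes only at $0$, and so it is proper.*

*Proof.* For large $n$, the module $L/t^nL_j$ is a submodule of $t^{-n}L_j/t^nL_j$. The latter is an iterated extension of copies of the stable module $\mathcal E_{p_j}$. This gives the inequality.

In case of equality, the submodule and the quotient are also such iterated extensions. By Theorem 3.1, $L$ then comes from an $\mathcal O_{X,p_j}$-submodule of $\mathbb C((t))$. The arc is smooth, so this submodule is $t^k\mathbb C[[t]]$.

The leading exponents $c_j$ are linearly independent in $\mathfrak M_{\mathbb Q}$ by (3.2), which gives algebraic independence. If $h(\theta)=0$ for some $\theta\in\mathfrak N$, then by continuity $\theta(F)=0$ for an adjacent chamber. Lemma 3.3(1) gives $\theta=0$. $\square$

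This proves part (1) of Theorem 1.2.

## 4. Crossing a wall

A *wall point* is an element $\theta\in\mathfrak N$ whose kernel in $\mathfrak M$ is $\mathbb Ze$, with $e\ne0$. Put $z=y^e$.

Let $c_j^\pm$ be the leading exponents of $\mathsf H_j$ at nearby generic points where $\pm e$ is positive. They differ by a multiple of $e$, so the number
$$\mu_j=\langle c_j^+,e\rangle=\langle c_j^-,e\rangle$$
is well defined. In this section we assume that some $\mu_j$ is nonzero. Such walls correspond to the walls of type $0$ in [CI]. After renumbering and changing the sign of $e$, we may assume that $\mu_1>0$.

Let $\mathcal B$ be the ring of series $\sum_{m\in\mathfrak M} a_my^m$ having finitely many terms with $\theta(m)\le c$, for each $c$. It is the ring $\Bbbk\langle z,z^{-1}\rangle$ of analytic functions on the unit circle over a complete valued field $\Bbbk$. So it is a principal ideal domain. It is closed under the Poisson bracket, and each element whose initial form is a monomial is a unit.

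**Proposition 4.1.** *There is a Poisson embedding $\iota:\mathbb C(\mathbb S)\to\operatorname{Frac}\mathcal B$ with the following properties.*

1. *On initial forms, $\iota$ acts by $y^m\mapsto y^mG_m(z)$. Here $G_m$ is a rational function with $G_m(0)=1$, and it depends only on $\langle e,m\rangle$.*
2. *Each $\iota(H_j)$ lies in $\mathcal B$, and its initial form is a monomial.*

When the wall is defined by a simple module without loops, $\iota$ is essentially a mutation. In general we use wall-crossing in the Hall algebra, in the manner of [KS, Na, Br]. The usual wall-crossing series cannot be used as they stand, because they can have infinitely many terms that become proportional when $y^\delta=1$. We construct a smaller class of modules that avoids this.

Write $d\succ0$ if $\theta(d)>0$, or if the image of $d$ in $\mathfrak M$ is a positive multiple of $e$. On any finite set of vectors, this order agrees with a generic functional near $\theta$ on the plus side. We use a chamber whose closure contains these functionals. Thus $c_j=c_j^+$ and $\mu_j=\operatorname{mult}_j(e)$.

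Since $e\notin F$, Lemma 3.3(2) applies to $\theta$. The words "semistable" and "Jordan–Hölder factor" refer to $\theta$.

### 4.1. The modules on the wall

Let $\mathcal W$ be the class of modules with $\theta=0$ all of whose nonzero submodules are $\succ0$. These modules are semistable.

Before choosing the $p_j$, fix auxiliary transversal arcs $\gamma'_j$ through general points $p'_j\in D_j$. Let $\mathcal C$ be the class of semistable modules all of whose Jordan–Hölder factors occur in some $\mathcal E_{p'_j}$.

Only finitely many collections of factors of total dimension $\delta$ arise in $\mathcal C$. By Lemma 3.3(2), the points $p\in D_j$ with $\mathcal E_p\in\mathcal C$ form a proper closed subset. We require $p_j$ to lie outside it. This condition depends only on the face of $\theta$ and on the chamber, so it can be imposed for all wall points at once.

**Lemma 4.2.** *We have $\mathcal W\subset\mathcal C$. Moreover, $\operatorname{Ext}^1(L_j,N)=0$ for all $j$ and all $N\in\mathcal W$.*

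*Proof.* Let $L'\subset V'$ be the lattice of $\gamma'_1$. Finite-dimensional quotients of $L'$ are never $\succ0$. So if all nonzero submodules of $N$ are $\succ0$, then $\operatorname{Ext}^3(N,L')=\operatorname{Hom}(L',N)^*=0$. Also $\operatorname{Ext}^1(N,L')=\operatorname{Hom}(N,V'/L')$. Therefore
$$\operatorname{mult}_1(N)=-\langle N,L'\rangle\le\hom(N,V'/L').\tag{4.1}$$

If $0\ne N\in\mathcal W$, the left side is positive. So there is a nonzero map $N\to V'/L'$. Its image is semistable, and its kernel lies in $\mathcal W$. By induction, $N$ has a filtration whose quotients are semistable submodules $N'\subset V'/L'$. In particular, $N\in\mathcal C$.

Every proper semistable submodule of $\mathcal E_{p_j}$ lies in $\mathcal W$, by Lemma 3.3(3) applied on the plus side. So a nonzero map from $\mathcal E_{p_j}$ to a module in $\mathcal C$ would have both kernel and image in $\mathcal C$. This is impossible, because $\mathcal E_{p_j}\notin\mathcal C$. Hence $\operatorname{Hom}(L_j,\mathcal C)=0$.

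The arcs $\gamma_j$ and $\gamma_1'$ are disjoint, so $\operatorname{Ext}^*(L_j,V'/L')=0$. For $N'$ as above, this gives
$$\operatorname{Ext}^1(L_j,N')=\operatorname{Hom}\bigl(L_j,(V'/L')/N'\bigr).$$
The right side vanishes, because $(V'/L')/N'$ is a union of modules in $\mathcal C$. $\square$

Let $W$ be the sum of all submodules of $V_1/L_1$ that lie in $\mathcal C$. It does not contain $t^{-1}L_1/L_1\cong\mathcal E_{p_1}$. So it is finite-dimensional by (2.1), and $W\in\mathcal W$ by Proposition 3.4. Put
$$\psi(N)=\hom\bigl(N,(V_1/L_1)/W\bigr).$$
This function is upper semicontinuous in families and subadditive in extensions. It vanishes on $\mathcal C$, by the maximality of $W$.

Let $\mathsf C$ be the monoid generated by the dimension vectors of the submodules of $W$. Its nonzero elements are $\succ0$. Fix a generic $\theta'\in\mathfrak N$ near $\theta$ on the plus side that is positive on the generators. Then only finitely many elements of $\mathsf C$ have bounded $\theta'$.

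Choose $\kappa_0$ so that $\psi(N')\le\kappa_0\theta(N')$ for all $N'\subset W$. This is possible, since the submodules with $\theta=0$ lie in $\mathcal C$. Define
$$\mathcal F=\{N:\ \underline{\dim}\,N'\in\mathsf C\text{ and }\psi(N')\le\kappa_0\theta(N')\text{ for all }N'\subset N\}.$$

**Lemma 4.3.**

1. *The class $\mathcal F$ is open in families, and it is closed under submodules and extensions.*
2. *The modules in $\mathcal F$ with $\theta=0$ are exactly the modules in $\mathcal W$.*
3. *If $\theta(N)$ and $\hom(N,W)$ are bounded and $N\in\mathcal F$, then $\dim N$ is bounded.*

*Proof.* (1) Openness follows from semicontinuity and the properness of quiver Grassmannians. A submodule of an extension is an extension of submodules, and $\psi$ is subadditive.

(2) A module in $\mathcal F$ with $\theta=0$ clearly lies in $\mathcal W$. Conversely, (4.1) also holds with $L_1$ in place of $L'$. The argument of Lemma 4.2 then filters each module in $\mathcal W$ by submodules of $V_1/L_1$ that lie in $\mathcal C$. These are submodules of $W$, and $W\in\mathcal F$.

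(3) The same inequality gives
$$\operatorname{mult}_1(N)\le\hom(N,W)+\psi(N)\le\hom(N,W)+\kappa_0\theta(N).$$
Write $\underline{\dim}\,N$ as a sum of generators of $\mathsf C$. The number of generators with $\theta>0$ is bounded. The others have $\operatorname{mult}_1>0$, so their number is bounded too. $\square$

### 4.2. Two identities in the Hall algebra

We use the motivic Hall algebra of finite-dimensional $\Lambda$-modules, completed by dimension; see [Br, §5]. It is spanned by families of modules over stacks of finite type with affine stabilizers. The relations are cutting and pasting, and geometric bijections. The product $a*b$ parametrizes extensions with submodule in $a$ and quotient in $b$.

Let $\mathbb L$ be the class of the affine line. An element is *regular* if it is a combination of families over varieties, with coefficients that have no pole at $\mathbb L=1$. On regular elements there is a map $\int$, obtained by evaluating the virtual Poincaré polynomial at $1$. It sends a family of dimension vector $d$ over a variety $Z$ to $\chi(Z)y^d$.

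We need Joyce's no-poles theorem [Jo, Theorem 8.7], in the form given in [Br, §5] and [BR]:

> *If $\mathcal F$ is an open class of modules closed under extensions and direct summands, then $\eta=(\mathbb L-1)\log1_{\mathcal F}$ is regular.*

Put $J=\int\eta$ and $\iota=\exp\{J,-\}$. The series $J$ is supported on $\mathsf C\setminus0$. Series supported on finitely many translates of $\mathsf C$ can be restricted to $\mathbb S$, and $\iota$ is a Poisson automorphism of the ring that they form.

Fix $j$ and write $V=V_j$. A *framed module* is a finitely generated module $N$ with a nonzero map $N\to V$ whose kernel $N_{\rm tor}$ is finite-dimensional. Its volume is the volume of its image plus $\underline{\dim}\,N_{\rm tor}$.

Framed modules form an ind-Artin stack. Indeed, take $r\notin\mathfrak p$ in the maximal ideal of $R$. In a bounded family, $r^kN$ embeds in $V$ for large $k$. This gives a canonical copy of $t^nL_0$ inside $N$ for large $n$. Then $N$ is determined by the finite-dimensional module $N/t^nL_0$ together with its map to $V/t^nL_0$.

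For finite-dimensional $A$ we have $\operatorname{Ext}^*(A,V)=0$. So an extension of a framed module and $A$, in either order, is framed in a unique way. Hence families of framed modules form a bimodule over the Hall algebra.

For regular $a$ in the algebra and regular $b$ in the bimodule, the element $(a*b-b*a)/(\mathbb L-1)$ is regular, and
$$\int\frac{a*b-b*a}{\mathbb L-1}=\Bigl\{\int a,\int b\Bigr\}.\tag{4.2}$$
To see this, stratify the pairs $(A,N)$ by the dimensions of their Hom and Ext groups. A pair contributes to $a*b$ the class
$$\mathbb L^{-\hom(N,A)}\bigl([A\oplus N]+(\mathbb L-1)[\mathbb P\operatorname{Ext}^1(N,A)]\bigr),$$
and similarly to $b*a$. So it enters the left side of (4.2) with weight
$$\operatorname{ext}^1(N,A)-\hom(N,A)-\operatorname{ext}^1(A,N)+\hom(A,N)=\langle A,N\rangle .$$
The same formula holds when $b$ lies in the Hall algebra.

**Lemma 4.4.** *Let $\mathcal N$ be the class of framed modules with $N_{\rm tor}\in\mathcal F$ and $\operatorname{Hom}(N,\mathcal F)=0$. Let $\mathcal P_i$ be the class of pairs $(N,s)$ with $N\in\mathcal F$, $s\in N_i$ and $\operatorname{Hom}(N/\Lambda s,\mathcal F)=0$. Put $Z_i=\int1_{\mathcal P_i}$. Then*
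$$\iota(\mathsf H_j)=\sum_{m\bmod\mathbb Z\delta}\chi\{N\in\mathcal N:\operatorname{vol}N=m\}\,y^m,\qquad \iota(y^m)=y^m\prod_iZ_i^{\langle S_i,m\rangle}.$$

*Proof.* The objects of $\mathcal N$ and $\mathcal P_i$ have no nontrivial automorphisms. Indeed, an automorphism differs from the identity by a map $N\to N_{\rm tor}$, or by a map $N/\Lambda s\to N$. So their classes are regular.

Let $N$ be framed, with $N_{\rm tor}\in\mathcal F$. The value of $\theta'$ is bounded below on the volumes of its framed submodules. So the quotients of $N$ that lie in $\mathcal F$ have bounded dimension. By Lemma 4.3(1) there is a largest such quotient, and its kernel lies in $\mathcal N$.

Thus $N$ is, in a unique way, an extension of a module in $\mathcal F$ by an object of $\mathcal N$. It is also, in a unique way, an extension of a lattice by a module in $\mathcal F$. Hence
$$1_{\mathcal F}*1_{\rm lattices}=1_{\mathcal N}*1_{\mathcal F}.$$
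Each volume receives finitely many contributions, because $\theta'$ is proper on $\mathsf C$ and $\theta'(\delta)=0$. Conjugation by $1_{\mathcal F}$ equals $\exp(\operatorname{ad}\eta/(\mathbb L-1))$. So (4.2) gives the first formula.

For the second formula, adjoin an element $w_i$ with $w_i\,a\,w_i^{-1}=\mathbb L^{d_i}a$ for $a$ of dimension vector $d$. Then $w_i1_{\mathcal F}w_i^{-1}$ is the class of all pairs $(N,s)$ with $N\in\mathcal F$ and $s\in N_i$. Taking the largest quotient of $N/\Lambda s$ in $\mathcal F$ gives
$$w_i1_{\mathcal F}w_i^{-1}=1_{\mathcal P_i}*1_{\mathcal F}.$$
Therefore $\iota(w_i^{-1})=w_i^{-1}Z_i$, where $\{w_i,y^d\}=d_iw_iy^d$. The monomial $y^m\prod w_i^{\langle S_i,m\rangle}$ commutes with every $y^d$, so $\iota$ fixes it. This gives the second formula. $\square$

### 4.3. Proof of Proposition 4.1

For $(N,s)\in\mathcal P_i$, a map $N\to W$ is determined by the image of $s$. So $\hom(N,W)\le\dim W_i$. By Lemma 4.3(3), $Z_i\in\mathcal B$.

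Thus $\iota$ maps $\mathbb C[\mathfrak M]$ into $\operatorname{Frac}\mathcal B$. It is injective because it preserves leading terms for $\theta'$, so it extends to $\mathbb C(\mathbb S)$.

On initial forms, $\iota$ acts by the formula of Lemma 4.4, with each $Z_i$ replaced by its initial form. This initial form is a polynomial in $z$ with constant term $1$. The action is also the Hamiltonian flow of the part of $J$ with $\theta=0$, which is a series in $z$. This proves (1).

Let $N\in\mathcal N$ have image $L$. Since $\operatorname{Hom}(N,W)=0$, we have $\hom(N_{\rm tor},W)\le\operatorname{ext}^1(L,W)$. The right side is bounded, as lattices form a bounded family up to multiplication by $t$. By Lemma 4.3(3), $\iota(H_j)\in\mathcal B$.

Finally, suppose that $\theta(\operatorname{vol}N)=\theta(c_j)$, the smallest possible value. Then $N_{\rm tor}\in\mathcal W$ and $\theta(\operatorname{vol}L)=\theta(c_j)$. Rescale so that $L\supset L_j$ but $L\not\supset t^{-1}L_j$.

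By Proposition 3.4, $L/L_j\in\mathcal W\subset\mathcal F$. As $N$ has no nonzero quotient in $\mathcal F$, we get $L=L_j$. By Lemma 4.2, the module $N_{\rm tor}$ is a direct summand of $N$, so it vanishes. Conversely, $L_j$ does lie in $\mathcal N$. Hence the initial form of $\iota(\mathsf H_j)$ is a nonzero multiple of $y^{c_j}$, which proves (2). $\square$

## 5. Wall-crossing implies a Liouville theorem

Put $K=\mathbb C(H_1,\dots,H_g)\subset\mathbb C(\mathbb S)$ and $\partial_j=\{H_j,-\}$. Call a discrete valuation ring of $\mathbb C(\mathbb S)$ *stable* if it contains $K$ and is preserved by every $\partial_j$.

**Theorem 5.1.** *A rational function that lies in every stable valuation ring is algebraic over $K$.*

*Proof.* Let $f\ne0$ be such a function. We claim that, for generic $\theta$, its leading exponent lies in the span of $c_1,\dots,c_g$.

The claim implies the theorem. Applied to the elements of $K[f]$, it shows that the valuation defined by $\theta$ has rational rank at most $g$ on $K(f)$. On $\mathbb C(\mathbb S)$ this valuation has rational rank $2g$. By Abhyankar's inequality, $\mathbb C(\mathbb S)$ has transcendence degree at least $g$ over $K(f)$. Hence $f$ is algebraic over $K$.

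The local rings of the divisors of the generic fibre in $\mathbb S$ are stable. So after multiplying by an element of $K$, we may assume that $f$ is a Laurent polynomial.

Choose a complete rational fan in $\mathfrak N$ such that, on each maximal cone, the leading exponents $m$ of $f$ and $c_j$ of $\mathsf H_j$ are constant. On each such cone define
$$\lambda_j=\langle c_j,m\rangle,\qquad \xi_j=\langle c_j,-\rangle\in\mathfrak N.$$
By (3.2) and $F^\perp=F$, it suffices to prove that all $\lambda_j$ vanish.

*Step 1: a sign at each wall.* Let $e$ be the primitive normal of a cone of codimension one, and use the notation of Section 4. We show that
$$(\lambda_j^--\lambda_j^+)\,\mu_j\ge0.\tag{5.1}$$
The left side does not depend on the sign of $e$. There is nothing to prove if all $\mu_j$ vanish. Otherwise choose a wall point $\theta$ in the cone, and apply Proposition 4.1.

Since $e\notin F$, the numbers $\theta(c_j^+)$ are linearly independent over $\mathbb Q$. So every nonzero polynomial in the $\iota(H_j)$ has a monomial initial form, and $\iota(K)\subset\mathcal B$. The derivations $\{\iota(H_j),-\}$ preserve $\mathcal B$ and its localizations.

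Hence the preimage under $\iota$ of the local ring of any maximal ideal of $\mathcal B$ is either a stable valuation ring or the whole field. It follows that $\iota(f)\in\mathcal B$.

The function $G_m$ is multiplicative in $m$ and depends only on $\langle e,m\rangle$. So its degree at infinity is $\kappa\langle e,m\rangle$ for a constant $\kappa$.

Write $\operatorname{in}_\theta f=y^{m^+}P(z)$ with $P(0)\neq0$, so that $m^-=m^++(\deg P)e$. The product $PG_{m^+}$ is a polynomial, so
$$k=\deg P+\kappa\langle e,m^+\rangle\ge0 .$$
For $H_j$ the corresponding product is constant, so $c_j^-=c_j^++\kappa\mu_je$. Expanding $\langle c_j^-,m^-\rangle$ gives $\lambda_j^--\lambda_j^+=k\mu_j$. This proves (5.1).

*Step 2: integration by parts.* View $\xi_j$ as a piecewise constant vector field on $\mathfrak N$. Let $w$ be a continuous, piecewise smooth function with compact support. Applying the divergence theorem on each maximal cone gives
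$$\int_{\mathfrak N}\lambda_j\,\xi_j(w)=\sum_{\rm walls}(\lambda_j^--\lambda_j^+)\,\mu_j\int_{\rm wall}w,\tag{5.2}$$
where each wall carries a positive multiple of Lebesgue measure.

Let $w_0$ be the composition of $h$ with a nonnegative bump function that is positive at $0$. It has compact support by Proposition 3.4. We have $\xi_j(h_i)=\langle c_j,c_i\rangle=0$, and so $\xi_j(w_0)=0$.

Taking $w=w_0$ in (5.2) and using (5.1), we see that every coefficient on the right vanishes. Now take $w(\theta)=w_0(\theta)\,\theta(m)$, where $m$ is the leading exponent of $f$ at $\theta$. Then $\xi_j(w)=\lambda_jw_0$, and (5.2) becomes $\int\lambda_j^2w_0=0$. Hence $\lambda_j=0$ on every cone. $\square$

## 6. The Liouville theorem implies that the fibres are abelian

Let $k$ be the algebraic closure of $K$ in $\mathbb C(\mathbb S)$. The generic fibre $\Sigma$ is smooth and geometrically connected over $k$. Choose a smooth projective compactification $\bar\Sigma$ whose boundary has simple normal crossings.

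The fields $\partial_j$ trivialize the tangent bundle of $\Sigma$. Let $\omega_1,\dots,\omega_g$ be the dual one-forms, and put $\omega=\omega_1\wedge\dots\wedge\omega_g$.

**Lemma 6.1.** *The forms $\omega_j$ have at most logarithmic poles on $\bar\Sigma$, and $\omega$ has no poles.*

*Proof.* Spread $\bar\Sigma$ out to a smooth family with relative normal crossings boundary, over a base that is étale over $\mathbb C^g$. The symplectic form $\sigma$ of $\mathbb S$ is a constant combination of the forms $d\log y^a\wedge d\log y^b$. So it is logarithmic on the total space.

Locally, lift $\partial/\partial H_j$ to a vector field tangent to the boundary. Contract $\sigma$ with this lift and restrict to the fibre. The result is $\pm\omega_j$, which is therefore logarithmic.

The form $\sigma^g$ is a constant multiple of $\omega\wedge dH_1\wedge\dots\wedge dH_g$. So a pole of $\omega$ gives a divisorial valuation, trivial on $K$, along which the invariant volume form of the torus has a pole. Such a valuation is the monomial valuation of some nonzero $\theta\in\mathfrak N$. Triviality on $K$ gives $h(\theta)=0$, contradicting Proposition 3.4. $\square$

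Let $P\subset\bar\Sigma$ be the union of the polar divisors of the $\omega_j$.

**Lemma 6.2.** *The centre of a stable valuation ring does not lie in $P$.*

*Proof.* Let $\mathcal O$ be the ring. Choose étale coordinates $t_1,\dots,t_g$ near its centre, adapted to the boundary. Write $\omega_j=\sum a_{ji}\,dt_i$.

The inverse of the matrix $(a_{ji})$ has entries $\partial_jt_i\in\mathcal O$. Also $\det(a_{ji})\in\mathcal O$, by Lemma 6.1. By Cramer's rule, all $a_{ji}$ lie in $\mathcal O$.

Suppose that $\omega_j$ has a pole along a component $t_1=0$ containing the centre. Global logarithmic forms are closed [De], so the residue along this component is a nonzero constant. Then $a_{j1}$ is a unit divided by $t_1$, and it does not lie in $\mathcal O$. This is a contradiction. $\square$

*Proof of Theorem 1.2(2) and (3).* Consider a covariant tensor that is regular at the centre of a stable valuation ring. Its value on the fields $\partial_j$ lies in that ring. By Lemma 6.2 and Theorem 5.1, we obtain
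$$H^0\bigl(\bar\Sigma,\Omega^1(\log P)\bigr)=\bigoplus_jk\,\omega_j,\qquad H^0\bigl(\bar\Sigma,K_{\bar\Sigma}^{\otimes r}\bigr)=k\,\omega^{\otimes r}\quad(r\ge1).$$

Pass to an algebraic closure of $k$. The quasi-Albanese map [Ii] goes from $\bar\Sigma\setminus P$ to a semiabelian variety $A$, and it identifies the invariant one-forms on $A$ with $H^0(\Omega^1(\log P))$. So $\dim A=g$, and the map is étale on $\Sigma$.

Suppose that $A$ is not proper. Then its invariant volume form has a simple pole at infinity. Its pullback $\omega$ then has a pole on some smooth model of $\bar\Sigma$, which contradicts Lemma 6.1. So $A$ is an abelian variety and $P=\emptyset$.

Thus $\bar\Sigma$ has Kodaira dimension $0$ and irregularity $g=\dim\bar\Sigma$. By Kawamata's theorem [Ka], the Albanese map of such a variety is birational. Being also étale on $\Sigma$, it embeds $\Sigma$ as an open subset of $A$.

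The forms $\omega_j$ are a basis of the invariant forms, so the $\partial_j$ are a basis of the invariant vector fields. These statements spread out from the generic fibre to general closed fibres. $\square$

## 7. McKay bigraphs

### 7.1. The algebra

Grade $\mathsf P=\operatorname{Sym}(U\oplus U')$ by $\deg U=1$ and $\deg U'=-1$. Then $\mathsf P_0$ is the coordinate ring of the conifold, and $\mathsf P_0^G$ is a normal Gorenstein domain. For $n\equiv\epsilon_v$ put
$$M_{v,n}=(\rho_v\otimes\mathsf P_n)^G,\qquad M_n=\bigoplus_vM_{v,n}.$$

The group generated by $G$ and the grading torus acts freely, with closed orbits, outside a subset of codimension two. Therefore
$$\operatorname{Hom}(M_{v,n},M_{w,m})=\operatorname{Hom}_G(\rho_v,\rho_w\otimes\mathsf P_{m-n}).$$

The algebra $\operatorname{End}(M_n\oplus M_{n+1})$ is Morita equivalent to a block of the skew group algebra of $G$ with $\operatorname{End}(\mathsf P_0\oplus\mathsf P_1)$. The latter is the standard noncommutative crepant resolution of the conifold [VdB, §8]. So our algebra is a noncommutative crepant resolution. Let $\Lambda^{(n)}$ be its completion at the vertex. By the formula above, $\Lambda^{(n+2)}=\Lambda^{(n)}$.

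The Koszul complexes of $U$ and $U'$ give sequences
$$M_{v,n}\xrightarrow{\alpha}\bigoplus_\Gamma M_{u,n+1}\xrightarrow{\beta}M_{v,n+2},\qquad M_{v,n+2}\xrightarrow{\alpha'}\bigoplus_\Delta M_{w,n+1}\xrightarrow{\beta'}M_{v,n}.\tag{7.1}$$
They are short exact away from the vertex.

Splice them and apply $\operatorname{Hom}(-,M_n\oplus M_{n+1})$. The result is the minimal projective resolution of $S_v$, because the Koszul homologies $\operatorname{Sym}U'$ and $\operatorname{Sym}U$ lie in degrees $\le0$ and $\ge0$. The vertices of level $n+1$ are treated in the same way, with $U$ and $U'$ interchanged. Hence $\Lambda^{(0)}$ has quiver $Q$, and $\Lambda^{(1)}$ has the opposite quiver.

### 7.2. A volume independent of time

Take an arc whose generic point lies under the free locus. Put $V_{v,n}=M_{v,n}\otimes\mathbb C((t))$. Lift the arc to a point of $\operatorname{Spec}\mathsf P$ over $\mathbb C((s))$, where $s^r=t$. Evaluation at this point identifies $V_{v,n}\otimes\mathbb C((s))$ with $\rho_v\otimes\mathbb C((s))$.

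For a $\mathbb C[[t]]$-lattice $L\subset V_{v,n}$, let $\operatorname{vol}L$ be $1/r$ times the dimension of $L\otimes\mathbb C[[s]]$ relative to $\rho_v\otimes\mathbb C[[s]]$. Extend this to all commensurable subspaces by relative dimension.

After evaluation, each sequence in (7.1) is obtained from an exact sequence of standard lattices by multiplying both maps by the same power of $s$. The two end terms have the same dimension, so these factors cancel. Thus $\operatorname{vol}$ is additive in both sequences.

### 7.3. Proof of Theorem 1.3

Fix the components $L_u$ of a lattice at level $n+1$. For a vertex $v$ of level $n$, let $L_\Gamma$ and $L_\Delta$ be the corresponding subspaces of the middle terms of (7.1). Let $e_\Gamma$ and $e_\Delta$ be their volumes.

The extensions to a $\Lambda^{(n)}$-lattice are given by independent choices of vector spaces
$$\beta'(L_\Delta)\subset L_v\subset\alpha^{-1}(L_\Gamma).$$
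The extensions to a $\Lambda^{(n+1)}$-lattice are given by independent choices
$$\beta(L_\Gamma)\subset L'_v\subset\alpha'^{-1}(L_\Delta).$$
Let $m,m'$ be the volumes of the two lower bounds, and let $\ell,\ell'$ be the lengths of the two intervals. Additivity gives
$$e_\Gamma=m+\ell+m',\qquad e_\Delta=m'+\ell'+m.\tag{7.2}$$

The resolution of $S_v$ shows that $\langle S_v,L\rangle=\ell'-\ell$. By (7.2) this equals $e_\Delta-e_\Gamma=\langle S_v,\operatorname{vol}L\rangle$. The same argument applies at level $n+1$. So $\operatorname{vol}$ satisfies (2.2) for every $n$, and it defines a function $\mathsf H^{(n)}$.

Integrate over the Grassmannians in each interval. The given components then contribute
$$\prod_uy_u^{\operatorname{vol}L_u}\prod_vy_v^{m}(1+y_v)^{\ell}\quad\text{to }\mathsf H^{(n)},\qquad \prod_uy_u'^{\,\operatorname{vol}L_u}\prod_vy_v'^{\,m'}(1+y'_v)^{\ell'}\quad\text{to }\mathsf H^{(n+1)}.$$
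Here $m,\ell,m',\ell'$ depend on $v$. One step of the $Y$-system is
$$y_v'=y_v^{-1},\qquad y_u'=y_u\prod_\Gamma(1+y_v)\prod_\Delta(1+y_v^{-1})^{-1}.$$
By (7.2), this substitution turns the second contribution into the first. Hence $\mathsf H^{(n+1)}(y')=\mathsf H^{(n)}(y)$ for positive real $y\in\mathbb T$. This is the mutation argument of [DWZ], applied to lattices.

The arc modules of $\Lambda^{(n)}$ and $\Lambda^{(n+2)}$ are isomorphic. After extending scalars, the isomorphism is a scalar in the identifications of §7.2. So it changes volumes by a multiple of $\delta$, and $\mathsf H^{(n+2)}=\mathsf H^{(n)}$. With these volumes, every $H_j$ is invariant under $\varphi$.

The eigenvalues of $A_\Gamma$ are traces $2\cos\alpha$ of elements of $G$. Choose an even $\Omega$ with $\Omega\alpha\in2\pi\mathbb Z$ for all of them.

We have $\ker B=\ker(A_\Gamma-A_\Delta)$. The exponent of a Casimir monomial evolves by $a(n+1)+a(n-1)=A_\Gamma a(n)$. On $\ker B$, the eigenvalues $\pm2$ come only from the elements $\pm(1,1)$ of $G$. Their eigenvectors span the white and black parts of $\delta$.

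So $\Omega$ steps fix $\delta$ and change any exponent in $\ker B$ by a multiple of $\delta$. Therefore $\varphi^{\Omega/2}$ preserves every leaf of $\mathbb T$.

A further power preserves each component of a general fibre. It is a birational Poisson map that fixes the $H_j$, so it preserves the fields $\partial_j$. A birational self-map of an abelian variety is an automorphism. An automorphism that fixes the invariant vector fields is a translation. $\square$

## 8. Theta functions

*Proof of Theorem 1.4.* The map $x\mapsto y$ is a surjective homomorphism from $(\mathbb C^*)^I$ to the leaf through the identity. For very general $x$, all $T_v(n)$ are nonzero, and Theorem 1.3 applies to the fibre through $y$.

Take $y$ as the origin of the abelian variety. Enlarge $\Omega$ so that $\varphi^{\Omega/2}$ is the translation by a point $u$ whose multiples have connected Zariski closure $A'$. Then $A'$ is an abelian subvariety.

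Each $Y_w(n)$ restricts to a rational function on $A'$, different from $0$ and $-1$. Replacing $n$ by $n+\Omega$ translates this function by $u$.

Let $D\subset A'$ be a prime divisor. Its translates $D+ku$ are pairwise distinct, because every nonzero multiple of $u$ generates a dense subgroup. Hence $Y_w(n)$ and $1+Y_w(n)$ are units along $D$ for all large $|n|$.

The $T$-system can be written as
$$T_v(n+1)T_v(n-1)\Big/\prod_\Gamma T_u(n)=1+Y_v(n)^{-1}.$$
By the choice of $\Omega$, the polynomial $\zeta^\Omega-2+\zeta^{-\Omega}$ is divisible by $\zeta+\zeta^{-1}-A_\Gamma$ in $\mathbb Z[A_\Gamma][\zeta^{\pm1}]$. So, for fixed $v$ and $n$, the ratio $T_v(n+\Omega)T_v(n-\Omega)/T_v(n)^2$ is a Laurent monomial in the functions $1+Y^{-1}$.

This ratio therefore defines a rational function $\rho$ on $A'$. It is regular and nonzero at each point $ku$, and
$$\tau_{k+1}\tau_{k-1}/\tau_k^2=\rho(ku).\tag{8.1}$$

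For each prime divisor $D$, let $t_D(k)$ be the solution of
$$t(k+1)-2t(k)+t(k-1)=\operatorname{ord}_{D+ku}\rho$$
that vanishes for $k\ll0$.

We claim that $t_D\ge0$. Over a finite extension of $\mathbb C(A')$, lift the $Y$-system to a $T$-system whose values at a very early time are units along $D$. All earlier values are then units too, so $t_D(k)$ is the order of $T_v(n+\Omega k)$. It is nonnegative by the Laurent phenomenon [FZ]. Starting at a very late time shows in the same way that the solution vanishing for $k\gg0$ is nonnegative.

The eventual slope of $t_D$ is $s_D=\sum_k\operatorname{ord}_{D+ku}\rho$, and so $s_D\ge0$. Translates of $D$ are numerically equivalent, and $\operatorname{div}\rho$ is numerically trivial. So the sum of the divisors $s_DD$, taken over orbits, is effective and numerically trivial. Hence every $s_D$ is zero.

Thus $t_D$ is eventually equal to a constant $t_\infty\ge0$. The solution that vanishes for $k\gg0$ is $t_D-t_\infty$. It is nonnegative, so $t_\infty=0$.

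We have $t_D(k)=t_{D+ku}(0)$. It follows that $\Theta=\sum_Dt_D(0)\,D$ is a finite effective divisor, and that it avoids all points $ku$.

Let $\vartheta$ be a theta function with divisor $\Theta$, and lift $u$ to the universal cover. Then $\vartheta(z+u)\vartheta(z-u)/\vartheta(z)^2$ is a rational function on $A'$ with the same divisor as $\rho$. So it is a constant multiple of $\rho$. Now (8.1) gives $\tau_k=a\,b^kc^{k^2}\vartheta(ku)$.

Finally, the functions $\vartheta(z+ju)\vartheta(z-ju)$, for $j=0,1,2,\dots$, are sections of a single line bundle on $A'$. So they are linearly dependent. Evaluating a linear relation among them at $z=ku$ gives the bilinear recurrence. $\square$
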